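\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gG}{\mathbf{G}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\ov}{\overline}
\newcommand{\der}{\mathrm{der}}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\newcommand{\adeg}{\operatorname{\widehat{deg}}}
\newcommand{\avsum}{\sideset{}{'}\sum}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}[section]
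\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[Zilber--Pink for asymmetric curves]{Zilber--Pink for asymmetric curves in unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for curves in unitary Shimura varieties of coprime signature under a condition on the slopes of two Hodge bundles. The condition holds for a Zariski open set of complete intersection curves of each large degree, and for explicit pencils of superelliptic curves. No degeneration is required. The proof extends the asymmetry argument of Habegger and Pila to groups of arbitrary rank.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the Zilber--Pink conjecture for the general complete intersection curve in each member of a family of Shimura varieties whose dimension and real rank are unbounded. Our results account for all special subvarieties, and they apply when the curve, or the Shimura variety itself, is complete. For curves, the conjecture reads as follows.

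\begin{conjecture}[Zilber--Pink]\label{conj:ZP}
Let $C$ be an irreducible curve in a Shimura variety $S$ which is Hodge generic, that is, contained in no proper special subvariety. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.
\end{conjecture}

The most studied case is $S=Y(1)^3$. Habegger and Pila \cite{HP12} settled it for \emph{asymmetric} curves, by playing a difference between the degrees of two coordinates against the near-invariance of the Faltings height under isogeny. Orr \cite{Orr} used the same principle for Hecke correspondences in $\cA_g\times\cA_g$. A second approach, through G-functions, led to results for curves that meet the boundary in a prescribed way, both in $Y(1)^n$ \cite{DO,Pap24,DOP} and in $\cA_g$ \cite{LGO}. The conjecture has recently been proved for all curves over $\Qbar$ in the threefolds $\cA_2$ \cite{OAI} and $Y(1)^3$ \cite{Pap26}. When $S$ has simple adjoint group, curves not defined over $\Qbar$ are covered by Barroero and Dill \cite[Thm.~A.2]{BD}, so we work over $\Qbar$ throughout.

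Daw, Orr and Papas \cite{DOP} point out that the argument of Habegger and Pila covers most curves in $Y(1)^3$, and that they do not see how to generalise it. We give a generalisation to unitary groups.

Let $E$ be a CM field and let $V$ be an $E$-vector space of dimension $n$, with a symplectic $\bQ$-bilinear form $\psi$ satisfying $\psi(\alpha x,y)=\psi(x,\bar\alpha y)$. Let $\gG$ be the group of $E$-linear similitudes of $\psi$. Fix an $\cO_E$-lattice on which $\psi$ is integral, and a neat congruence subgroup $\Gamma\subset\gG^\der(\bQ)$ preserving it. We obtain a connected Shimura variety $S=\Gamma\backslash X^+$ over $\Qbar$ and a polarised abelian scheme $\cA\to S$ with an action of $\cO_E$. The Hodge bundle $\omega$ of $\cA$ is the sum of eigenbundles $\omega_\tau$, indexed by the embeddings $\tau\colon E\to\Qbar$. Their ranks $p_\tau$ satisfy $p_\tau+p_{\bar\tau}=n$.

We fix one embedding $\sigma$ and put $p:=p_\sigma$ and $q:=p_{\bar\sigma}$. We say that $S$ has \textbf{coprime signature} if
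\[ p,q\geq2,\qquad \gcd(p,q)=1,\qquad p_\tau\neq p\ \text{ for all }\tau\neq\sigma. \]
Given the first two conditions, the third is automatic if $E$ is imaginary quadratic. It is also automatic if $[E:\bQ]>2$ and all the other signatures are definite, in which case $S$ is compact.

By a \emph{curve} $C\to S$ we mean a non-constant morphism over $\Qbar$ from a smooth irreducible curve. The pullback of $\cA$ extends to a semiabelian scheme over the smooth compactification $\ov C$, so the $\omega_\tau$ extend to vector bundles on $\ov C$. Let $\mu_1,\dots,\mu_p$ and $\nu_1,\dots,\nu_q$ be the Harder--Narasimhan slopes of $\omega_\sigma$ and $\omega_{\bar\sigma}$ on $\ov C$, listed with multiplicity.

\begin{definition}
The curve $C\to S$ is \textbf{asymmetric} if
\[ \sum_{i\in I}\mu_i\neq\sum_{j\in J}\nu_j \]
for all $I\subset\{1,\dots,p\}$ and $J\subset\{1,\dots,q\}$ with $0<|I|+|J|<n$.
\end{definition}

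Our main result is the following.

\begin{theorem}\label{teo:main}
Suppose that $S$ has coprime signature, and let $C\to S$ be an asymmetric curve. Then all but finitely many $s\in C(\bC)$ are Hodge generic in $S$ and satisfy $\End(\cA_s)=\cO_E$. In particular, Conjecture \ref{conj:ZP} holds for the image of $C$.
\end{theorem}

Asymmetry is the typical behaviour. Let $S^*$ be the Baily--Borel compactification of $S$, and let $\cO(1)$ be a very ample line bundle on $S^*$ extending a power of $\det\omega$.

\begin{theorem}\label{teo:general}
Suppose that $S$ has coprime signature. For every sufficiently large $m$, there is a dense Zariski open subset of $|\cO(m)|^{\dim S-1}$ whose $\Qbar$-points all cut out complete asymmetric curves in $S$. Conjecture \ref{conj:ZP} holds for these curves.
\end{theorem}

The condition can also be checked by hand. The following pencils have finite local monodromy everywhere, so results that require a degeneration do not apply to them.

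\begin{theorem}\label{teo:pencil}
Let $\ell$ be an odd prime and $k$ an integer with $(\ell-1)k\geq6$. Let $P\in\Qbar[x]$ be squarefree of degree $\ell k-1$. Then the Jacobian of
\[ y^\ell=P(x)(x-t) \]
has endomorphism ring $\bZ[\zeta_\ell]$ for all but finitely many $t\in\bC$.
\end{theorem}

For parameters $t$ of bounded degree over $\bQ$, statements of this kind go back to \cite{EHK,CT}. Theorem \ref{teo:pencil} places no restriction on the degree.

These theorems rest on a height bound that is valid in every signature. Call $s\in C(\bC)$ \textbf{exceptional} if there is an $f\in\End(\cA_s)\setminus\cO_E$ commuting with $\cO_E$. Let $\Delta(s)\geq2$ be the least value of $\tr(ff^\dagger\mid H_1(\cA_s,\bQ))$ among such $f$, where $\dagger$ is the Rosati involution. Let $h\geq1$ be a Weil height on $\ov C$ attached to a divisor of degree one. Fix a number field $K_0$ over which all the data are defined, and put $d(s):=[K_0(s):\bQ]$.

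\begin{theorem}\label{teo:ht}
Let $C\to S$ be an asymmetric curve and let $\epsilon>0$. There is a constant $c$ such that every exceptional point $s\in C(\Qbar)$ satisfies
\[ h(s)\leq c\,\bigl(\Delta(s)^\epsilon+\log d(s)\bigr). \]
\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{conj:ZP} for every curve in $S$. Nor does our method reach the remaining curves in $Y(1)^4$, which are listed as open in \cite{ADEF}. That paper also cites a December 2026 preprint of OpenAI entitled \emph{Effective Zilber--Pink for mixed Shimura varieties}. We have not seen this preprint and cannot say how its results compare with ours. Nothing here depends on it.
\end{remark}

\subsection*{Ideas of the proof}

At an exceptional point $s$, the extra endomorphism has eigenspaces $M\subset\omega_{\sigma,s}$ and $M'\subset\omega_{\bar\sigma,s}$ with $0<\dim M+\dim M'<n$. We estimate the difference $\adeg M-\adeg M'$ of their Arakelov degrees in two ways.

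First, $M$ and $M'$ are the images of projectors of small height. This forces their degrees to be close to $h(s)\sum_I\mu_i$ and $h(s)\sum_J\nu_j$ for some $I$ and $J$. On an asymmetric curve, the difference therefore has the order of magnitude of $h(s)$.

Second, $\det M\otimes(\det M')^\vee$ is the determinant of an eigenspace in de Rham cohomology, and so belongs to a Hodge structure of CM type. We compare it with a CM abelian variety, whose height is small by the averaged Colmez formula. This step takes the place of the isogeny inequality for Faltings heights in \cite{HP12}. Passing to a determinant in order to reach a CM Hodge structure is an idea of Gross \cite{Gross} and Deligne \cite{Del82}. Measuring the result with $p$-adic Hodge theory follows Colmez \cite{Colmez} and Pila--Shankar--Tsimerman \cite{PST}.

Coprimality is used twice. It shows that a complete curve is asymmetric as soon as $\omega_\sigma$ and $\omega_{\bar\sigma}$ are semistable of positive degree. By a theorem of Serre, applied as in Ribet \cite{Ribet}, it also shows that every point of a proper special subvariety is exceptional.

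\subsection*{Structure of the paper}

Section \ref{sec:prelim} fixes notation and records the results that we quote. Section \ref{sec:eigen} contains the comparison with a CM abelian variety. Theorem \ref{teo:ht} is proved in Section \ref{sec:height}. In Section \ref{sec:finite}, we deduce the other theorems by the Pila--Zannier strategy. The two semistability statements needed for Theorems \ref{teo:general} and \ref{teo:pencil} are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

We regard $\Qbar$ as a subfield of $\bC$, and write $D_F$ for the absolute value of the discriminant of a number field $F$.

\subsection{Normed spaces}

For a place $v$ of $\bQ$, let $\bC_v$ be the completed algebraic closure of $\bQ_v$, with its standard absolute value. We identify a finite place with its prime number. For a number field $K$, we abbreviate
\[ \avsum_\iota:=\frac1{[K:\bQ]}\sum_v\ \sum_{\iota\colon K\to\bC_v}. \]

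A \textbf{normed space} over $K$ is a finite-dimensional $K$-vector space $M$ with an $\cO_K$-lattice and, for each $\iota\colon K\to\bC$, a Hermitian norm on $M\otimes_\iota\bC$. The lattice defines norms $\|\cdot\|_\iota$ at the finite places. Subspaces, duals, tensor products and exterior powers inherit this structure. For $0\neq x\in M$, put
\[ \adeg(x):=-\avsum_\iota\log\|x\|_\iota. \]
Put $\adeg M:=\adeg(x)$ for any generator $x$ of $\det M$. These quantities do not change when $K$ is enlarged. An isomorphism $u\colon L\to L'$ between the underlying spaces of two normed lines satisfies
\begin{equation}\label{eqn:lines}
\adeg L-\adeg L'=\avsum_\iota\log\|u\|_\iota.
\end{equation}
For a linear map $e$, put $h^+(e):=\sum'_\iota\log\max\{1,\|e\|_\iota\}$.

\subsection{Abelian varieties}\label{sec:av}

Let $(A,\lambda)$ be a polarised semistable abelian variety of dimension $g$ over $K$. The N\'eron model and the Riemann forms make $\Lie A$ and its dual $\omega_A$ into normed spaces. On $H^1(A,\cO_A)=\Lie A^\vee$ we use the N\'eron lattice of $A^\vee$, together with the Hermitian norms transported from $\Lie A$ by $\lambda$. We write $\hF$ for the stable Faltings height. In the following facts, the constants depend only on $g$ unless indicated otherwise.

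\begin{itemize}
\item[(A1)] We have $\adeg\omega_A=\hF(A)+\frac14\log\deg\lambda+O(1)$. Every line in $\Lie A$ has degree at most $c(\max\{1,\hF(A)\}+\log\deg\lambda)$. This is due to Bost \cite{Bost}; see \cite{Gaudron} for explicit versions.
\item[(A2)] If $A$ has complex multiplication by the maximal order of a CM field $F$ of degree $2g$, then $\hF(A)\ll_\epsilon D_F^\epsilon$. This is Tsimerman's consequence \cite[\S3]{Tsi} of the averaged Colmez formula \cite{AGHM,YZ}.
\item[(A3)] The discriminant of $\End(A_{\Qbar})$ for the form $\tr(f_1f_2^\dagger)$ is at most
\[ c\bigl([K:\bQ]\max\{1,\hF(A)\}\bigr)^\kappa, \]
where $c$ may also depend on $\deg\lambda$. This is the endomorphism estimate of Masser and W\"ustholz \cite{MW}.
\end{itemize}

Suppose that a CM field $F$ is embedded in $\End(A)\otimes\bQ$, and that $\dagger$ induces complex conjugation on $F$. We allow the identity $1_F$ to be an idempotent other than $1$. Let $m\geq1$ be an integer with $m\cO_F\subset\End(A)$. For $\tau\colon F\to K$, the projector onto the $\tau$-eigenspace is
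\[ e_\tau=\sum_i\tau(\beta_i^*)\beta_i, \]
where $(\beta_i)$ is a basis of $\cO_F$ and $(\beta_i^*)$ is its dual for the trace form. On each of the three normed spaces above, $e_\tau$ is an orthogonal projector at the archimedean places, and
\begin{equation}\label{eqn:projector}
\|e_\tau\|_\iota\leq|mD_F|_v^{-1}\quad\text{at the finite places.}
\end{equation}
The same bound holds on \'etale cohomology. We indicate eigenspaces by a subscript $\tau$ and give them the subspace norms.

\subsection{Hodge classes and the Hodge--Tate sequence}\label{sec:HT}

By Deligne \cite[Thm.~2.11]{Del82}, every Hodge class on $A_\bC$ is absolutely Hodge. Thus its de Rham component is defined over $\Qbar$, and every conjugate of that component comes from a Hodge class on the conjugate variety. The Galois group acts on the $\bQ$-space of Hodge classes through a finite quotient \cite[Prop.~2.9]{Del82}. By Minkowski's bound for finite linear groups, all these classes are defined over an extension of $K$ of degree $O_g(1)$. By Blasius \cite[Thm.~0.3]{Bla}, their \'etale and de Rham components correspond under the comparison isomorphism at every finite place.

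Let $v$ be a prime and choose $\iota\colon\Qbar\to\bC_v$. After a choice of generator of $\bZ_v(1)$, the comparison isomorphism induces the Hodge--Tate sequence
\begin{equation}\label{eqn:HT}
0\to\Lie A^\vee\otimes_\iota\bC_v\to H^1(A_\bC,\bZ)\otimes\bC_v\to\omega_A\otimes_\iota\bC_v\to0.
\end{equation}
We give the middle term the norm defined by $H^1(A_\bC,\bZ)$.

\begin{lemma}\label{lem:HT}
The subspace and quotient norms on the outer terms of \eqref{eqn:HT} differ from the N\'eron norms by a factor of at most $v^{2/(v-1)}$.
\end{lemma}

\begin{proof}
Let $G$ be the $v$-divisible group of the Raynaud extension of $A^\vee$ at $\iota$. Its Lie algebra is the N\'eron lattice in $\Lie A^\vee$, and $T_vG$ is a direct summand of $T_vA^\vee$ as a $\bZ_v$-module. Up to sign, the first map of \eqref{eqn:HT} is the first map of the Hodge--Tate sequence of $G$, followed by this inclusion. The integral Hodge--Tate complex of a $v$-divisible group has cohomology killed by $v^{2/(v-1)}$ \cite[Thm.~II.1.1]{Far}. This proves the assertion for the subspace norm. The second map of \eqref{eqn:HT} is, up to sign, the transpose of the first map for the dual abelian variety. The assertion for the quotient norm follows.
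\end{proof}

\subsection{Curves}\label{sec:curves}

Replacing $C$ by a finite cover multiplies all slopes by the degree of the cover, and changes $h$ and $d$ by bounded factors. We may therefore make such replacements, and enlarge $K_0$, whenever convenient.

A vector bundle $\cE$ on $\ov C$ acquires \textbf{model norms} on its fibres once we choose an extension to a projective integral model of $\ov C$ and continuous Hermitian metrics. A morphism of vector bundles is bounded for model norms, uniformly in the point, and the bound is $1$ above almost all primes. Hence a change of model norms alters $\adeg$ by $O(1)$.

For $s\in C(\Qbar)$, the fibre $\omega_s=\omega_{\cA_s}$ also carries the norms of Section \ref{sec:av}, which we use by default. The two structures are close.

\begin{lemma}\label{lem:compare}
The identity map between the default norms and the model norms on $\omega_s$, taken in either direction, has $h^+\ll\log(2h(s))$. In particular, $\max\{1,\hF(\cA_s)\}\ll h(s)$.
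\end{lemma}

\begin{proof}
By Gabber's lemma \cite[1.6]{Del85}, after passing to a finite cover, $\cA$ extends to a semiabelian scheme over a projective integral model of $\ov C$. Its pullback along $s$ is the connected N\'eron model of $\cA_s$, so the norms can be taken to agree at the finite places.

Near a point of $\ov C\setminus C$ with local parameter $z$, the Hodge metric and a continuous metric differ by a factor of at most a power of $\log(1/|z|)$ \cite{Schmid}. The average over the archimedean places of the local heights $\log(1/|z|)$ is $O(h(s))$. The claim now follows from the concavity of the logarithm, and its last assertion from (A1).
\end{proof}

\section{Degrees of eigenspaces}\label{sec:eigen}

In this section we show that complex conjugate eigenspaces of $\omega_A$ have nearly the same degree. The bound does not involve the height of $A$.

\begin{proposition}\label{prop:eigen}
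Let $(A,\lambda)$, $F$ and $m$ be as in Section \ref{sec:av}, and put
\[ Z:=mD_F\deg(\lambda)[K:\bQ]. \]
For every $\tau\colon F\to\Qbar$ and every $\epsilon>0$, we have
\[ \bigl|\adeg\omega_{A,\tau}-\adeg\omega_{A,\bar\tau}\bigr|\ll_{g,\epsilon}D_F^\epsilon+\log Z. \]
\end{proposition}

The proof occupies the rest of the section. Write $h_\tau(A)$ for the difference to be bounded. We may freely replace $K$ by an extension of degree $Z^{O(1)}$. In particular, we may assume that $K$ contains the normal closure of $F$ and that all abelian varieties below are semistable over $K$.

\subsection{Reductions}

Put $\Lambda:=H_1(A_\bC,\bZ)$, and let $B$ be the abelian variety with period lattice $\Lambda_B:=m\cO_F\Lambda\subset\Lambda$. It is defined over $K$, being the quotient of $A^{[F:\bQ]}$ by the identity component of the kernel of $(x_i)\mapsto\sum(m\beta_i)x_i$. It carries a unital action of $\cO_F$.

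The inclusion of lattices and the map $m1_F$ give homomorphisms $i\colon B\to A$ and $j\colon A\to B$ with $ji=m$ and $ij=m1_F$. Polarise $B$ by $i^*\lambda$, and let $\delta$ be the degree of this polarisation. The orthogonal sum $\Lambda_B\oplus m(1-1_F)\Lambda$ lies between $m\Lambda$ and $\Lambda$, so $\delta\leq m^{4g}\deg\lambda$.

On each eigenspace of $F$, the map $i^*$ is an isometry at the archimedean places. It is integral at the finite places, and its inverse is $j^*/m$. Hence
\[ h_\tau(A)=h_\tau(B)+O(\log Z). \]

Consider the normed line
\[ L_\tau(B):=\det H^1_{DR}(B/K)_\tau=\det\omega_{B,\tau}\otimes\det(\Lie B^\vee)_\tau. \]
The polarisation identifies $(\Lie B^\vee)_\tau$ with $(\Lie B)_{\bar\tau}$, which is the dual of $\omega_{B,\bar\tau}$. These identifications are isometries at the archimedean places. By \eqref{eqn:projector}, they distort norms at the finite places by a factor of at most $|\delta D_F|_v^{-1}$. Therefore
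\begin{equation}\label{eqn:L}
\adeg L_\tau(B)=h_\tau(B)+O(\log Z).
\end{equation}

\subsection{A CM abelian variety}

Put $a:=\dim_FH^1(B_\bC,\bQ)$. For each embedding $\rho$ of $F$, put $r_\rho:=\dim\omega_{B,\rho}$, so that $r_\rho+r_{\bar\rho}=a$. We can therefore choose CM types $\Phi_1,\dots,\Phi_a$ of $F$ such that each $\rho$ belongs to exactly $r_\rho$ of them. Let
\[ B_i:=\bC^{\Phi_i}/\cO_F,\qquad B^0:=B_1\times\dots\times B_a. \]

The lattice $\cO_F$ has covering radius $O(D_F^{1/2})$ in $F\otimes\bR$. It thus contains purely imaginary elements $\xi$ of size $O(D_F^{1/2})$ whose imaginary parts have any prescribed signs on $\Phi_i$. The forms $\tr_{F/\bQ}(\xi x\bar y)$ give polarisations of the $B_i$, whose product has degree $\delta^0\leq D_F^{O(1)}$. By the main theorem of complex multiplication, $B_i$ with its action and polarisation is defined over a ray class field of bounded conductor of its reflex field. This field has degree $D_F^{O(1)}$, so we may assume that it lies in $K$.

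By (A1), (A2) and \eqref{eqn:projector}, each of the lines $\omega_{B_i,\rho}$, for $\rho\in\Phi_i$, has degree at least $-c_\epsilon D_F^\epsilon$. By Hadamard's inequality, the sum of their degrees is at most $\adeg\omega_{B_i}\leq c_\epsilon D_F^\epsilon$. Each of these degrees is therefore $O_\epsilon(D_F^\epsilon)$. It follows that
\begin{equation}\label{eqn:CM}
|h_\tau(B^0)|\ll_\epsilon D_F^\epsilon.
\end{equation}

The spaces $\bigwedge^a_FH^1(B_\bC,\bQ)$ and $\bigwedge^a_FH^1(B^0_\bC,\bQ)$ are one-dimensional over $F$. They are direct summands of the Hodge structures $H^a(B_\bC,\bQ)$ and $H^a(B^0_\bC,\bQ)$, and in both the $\rho$-eigenline has type $(r_\rho,r_{\bar\rho})$. Hence any $F$-linear isomorphism
\[ u\colon\textstyle\bigwedge^a_FH^1(B_\bC,\bQ)\to\bigwedge^a_FH^1(B^0_\bC,\bQ) \]
is given by a Hodge class on $B\times B^0$. By Minkowski's bound for ideal classes, we can choose $u$ so that it maps $\det_{\cO_F}H^1(B_\bC,\bZ)$ into $\det_{\cO_F}H^1(B^0_\bC,\bZ)$ with index $N\leq D_F^{1/2}$.

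By Section \ref{sec:HT}, we may assume that the de Rham component of $u$ is defined over $K$. It gives isomorphisms $u_\rho\colon L_\rho(B)\to L_\rho(B^0)$. Formula \eqref{eqn:L} applies to $B^0$ as well as to $B$. In view of \eqref{eqn:lines} and \eqref{eqn:CM}, it remains to prove that
\begin{equation}\label{eqn:goal}
\avsum_\iota\log\|u_\tau\|_\iota=O(\log Z).
\end{equation}

\subsection{Finite places}

Let $v$ be a prime, let $\iota\colon K\to\bC_v$, and extend $\iota$ to $\Qbar$. The determinant of the $\iota\tau$-part of \eqref{eqn:HT} is an isomorphism
\[ L_\tau(B)\otimes_\iota\bC_v\cong\bigl({\det}_{\cO_F}H^1(B_\bC,\bZ)\bigr)\otimes_{\cO_F,\iota\tau}\bC_v. \]
By Lemma \ref{lem:HT} and \eqref{eqn:projector}, the logarithm of its norm is
\[ O\Bigl(\frac{\log v}{v-1}-\log|D_F|_v\Bigr). \]
The same holds for $B^0$. By Blasius's theorem, these two isomorphisms carry $u_\tau$ to $u\otimes1$. Hence there is a constant $c=c(g)$ such that
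\begin{equation}\label{eqn:local}
\bigl|\log\|u_\tau\|_\iota\bigr|\leq c\Bigl(\frac{\log v}{v-1}-\log|ND_F|_v\Bigr).
\end{equation}

The sum of the right-hand side over all primes diverges, but most terms on the left vanish. Indeed, $u_\tau$ and the two lattices are defined over $K$. So $\log\|u_\tau\|_\iota$ is an integer multiple of $(\log v)/e$, where $e\leq[K:\bQ]$ is a ramification index. By \eqref{eqn:local}, it is zero whenever $v\nmid ND_F$ and $v>c[K:\bQ]+1$.

Summing \eqref{eqn:local} over the remaining primes, and using $\sum_{v\leq x}(\log v)/(v-1)\ll\log x$, we see that the finite places contribute $O(\log Z)$ to \eqref{eqn:goal}.

\subsection{Archimedean places}

The polarisation of $B$ induces a symplectic form on $H^1(B_\bC,\bQ)$, whose discriminant on $H^1(B_\bC,\bZ)$ is $1/\delta$. Write this form as $\tr_{F/\bQ}\Psi$, with $\Psi$ skew-Hermitian over $F$, and define $\Psi^0$ in the same way for $B^0$. There is a $\theta\in F^\times$ such that
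\[ (\det\Psi^0)(ux,uy)=\theta\cdot(\det\Psi)(x,y). \]
On an $\cO_F$-lattice of rank $a$, the discriminant of $\tr_{F/\bQ}\Psi$ is $D_F^a$ times the norm of the fractional ideal generated by the values of $\det\Psi$ on the determinant of the lattice. Consequently
\[ |\mathrm N_{F/\bQ}(\theta)|=N^2\delta/\delta^0. \]

In de Rham cohomology, the polarisations give perfect pairings $\langle\ ,\ \rangle$ between $L_\tau$ and $L_{\bar\tau}$. Comparison with Betti cohomology shows that
\[ \langle u_\tau x,u_{\bar\tau}y\rangle=\tau(\theta)\langle x,y\rangle. \]
This is an identity over $K$, so it can be transported along any $\iota\colon K\to\bC$.

Complex conjugation on the Betti cohomology of $B\otimes_\iota\bC$ exchanges $L_\tau\otimes_\iota\bC$ and $L_{\bar\tau}\otimes_\iota\bC$, because $F$ is a CM field. The Hermitian form attached to the polarisation makes $H^{1,0}$ and $H^{0,1}$ orthogonal, and on each it is the Hodge metric up to sign. Taking determinants, we obtain
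\[ \|x\|_\iota^2=c'\,|\langle x,\bar x\rangle|\qquad(x\in L_\tau\otimes_\iota\bC), \]
where $c'$ depends only on $r_\tau$ and $r_{\bar\tau}$. This holds for both $B$ and $B^0$.

Since $u$ is absolutely Hodge, its conjugate under $\iota$ is a rational map on Betti cohomology, and so commutes with complex conjugation. Therefore $\|u_\tau\|_\iota^2=|\iota\tau(\theta)|$. The archimedean places thus contribute
\[ \frac{\log|\mathrm N_{F/\bQ}(\theta)|}{2[F:\bQ]}=O(\log Z) \]
to \eqref{eqn:goal}. This proves Proposition \ref{prop:eigen}. \qed

\section{Proving Theorem \ref{teo:ht}}\label{sec:height}

We first show that the degree of a direct summand of a single fibre is governed by the slopes of the bundle.

\subsection{Direct summands}

\begin{lemma}\label{lem:slope}
Let $\cE$ be a vector bundle on $\ov C$ with model norms, and let $\epsilon>0$. There is a constant $c$ with the following property. Let $s\in\ov C(\Qbar)$, and let $x\in\cE_s$ and $y\in\cE_s^\vee$ satisfy $y(x)\neq0$. Then some Harder--Narasimhan slope $\mu$ of $\cE$ satisfies
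\[ \adeg(x)\leq(\mu+\epsilon)h(s)+c,\qquad \adeg(y)\leq(-\mu+\epsilon)h(s)+c. \]
\end{lemma}

\begin{proof}
We may assume that $\epsilon\in\bQ$. Let $H$ be the divisor defining $h$. Suppose first that $\cG$ is a semistable bundle of slope $\mu$, and let $\pi$ be the projection to $\ov C$ from the variety of lines in the fibres of $\cG$. The class $\cO(1)+\mu\,\pi^*H$ is nef \cite[Prop.~6.4.11]{Laz} and relatively ample. Hence $\cO(1)+(\mu+\epsilon)\pi^*H$ is ample, and its height is bounded below. Since $z\mapsto-\adeg(z)$ is a Weil height for $\cO(1)$, we obtain
\begin{equation}\label{eqn:semistable}
\adeg(z)\leq(\mu+\epsilon)h(s)+O(1)\qquad(0\neq z\in\cG_s).
\end{equation}

Now let $0=\cE_0\subset\cE_1\subset\cdots$ be the Harder--Narasimhan filtration of $\cE$, with quotients $\cG_i$. Let $j$ be minimal with $x\in\cE_{j,s}$, and let $\mu$ be the slope of $\cG_j$. The image $\bar x$ of $x$ in $\cG_{j,s}$ is non-zero and $\adeg(x)\leq\adeg(\bar x)+O(1)$. So \eqref{eqn:semistable} gives the first inequality.

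Let $i$ be minimal such that $y$ does not vanish on $\cE_{i,s}$. Then $y$ lies in the fibre of the subbundle $(\cE/\cE_{i-1})^\vee$ of $\cE^\vee$ and has non-zero image in $\cG_{i,s}^\vee$. Since $y(x)\neq0$, we have $i\leq j$, so $\cG_i^\vee$ is semistable of slope at most $-\mu$. The second inequality follows in the same way.
\end{proof}

\begin{lemma}\label{lem:summand}
Let $\epsilon>0$. There is a constant $c$ with the following property. Let $s\in C(\Qbar)$, and let $e$ be an idempotent endomorphism of $\omega_{\sigma,s}$ whose image $M$ has dimension $b$. Then there is a set $I\subset\{1,\dots,p\}$ with $|I|=b$ such that
\[ \Bigl|\adeg M-h(s)\sum_{i\in I}\mu_i\Bigr|\leq\epsilon h(s)+b\,h^+(e)+c. \]
The same holds for $\omega_{\bar\sigma}$ and the $\nu_j$.
\end{lemma}

\begin{proof}
We may assume that $b\geq1$. Let $x$ generate $\det M\subset\bigwedge^b\omega_{\sigma,s}$, and define the linear form $y$ by $\bigwedge^be=y(\cdot)\,x$. Then $y(x)=1$ and $\|x\|_\iota\|y\|_\iota\leq\|e\|_\iota^b$ for all $\iota$. Hence
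\[ \adeg(x)+\adeg(y)\geq-b\,h^+(e). \]

In characteristic zero, tensor products and exterior powers of semistable bundles are semistable. So the slopes of $\bigwedge^b\omega_\sigma$ are the sums $\sum_I\mu_i$ with $|I|=b$. Apply Lemma \ref{lem:slope} to this bundle, with $\epsilon/2$ in place of $\epsilon$. By Lemma \ref{lem:compare}, passing from model norms to the default norms costs $O(\log(2h(s)))$, which is at most $\epsilon h(s)/2+O(1)$. The first inequality of Lemma \ref{lem:slope} bounds $\adeg M=\adeg(x)$ from above. The second, together with the last display, bounds it from below.
\end{proof}

\subsection{Proof of Theorem \ref{teo:ht}}\label{sec:proof-ht}

Let $s\in C(\Qbar)$ be exceptional, put $A:=\cA_s$ and $\Delta:=\Delta(s)$, and let $f_0$ realise $\Delta$. Over a number field of degree $O(d(s))$, the variety $A$ is semistable and all its endomorphisms are defined.

Fix a non-zero $\xi\in\cO_E$ with $\bar\xi=-\xi$. At least one of $f_0+f_0^\dagger$ and $\xi(f_0-f_0^\dagger)$ lies outside $E$. A fixed integer multiple of it is an $E$-linear endomorphism $f$ of $A$ satisfying
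\begin{equation}\label{eqn:f}
f=f^\dagger,\qquad f\notin E,\qquad \tr(ff^\dagger)\ll\Delta.
\end{equation}

The commutative algebra $E[f]$ has a positive involution which is non-trivial on $E$. It is therefore a product of CM fields, and $\dagger$ acts on each by complex conjugation. Let $F$ be one of these fields, and extend $\sigma$ to an embedding $\tau$ of $F$. Put
\[ a:=\dim_F\bigl(1_FH_1(A_\bC,\bQ)\bigr)=\dim\omega_{A,\tau}+\dim\omega_{A,\bar\tau}. \]
We have $0<a<n$, since $a=n$ would force $E[f]=F=E$.

The order $\cO_E[f]$ is spanned by the products of a fixed basis of $\cO_E$ with $1,f,\dots,f^{n-1}$. All eigenvalues of these products are at most $\Delta^{O(1)}$ in absolute value. The order thus has discriminant at most $\Delta^{O(1)}$. If $m$ is its index in the maximal order, then $m\cO_F\subset\End(A)$ and $mD_F\leq\Delta^{O(1)}$. By Proposition \ref{prop:eigen},
\begin{equation}\label{eqn:upper}
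\bigl|\adeg\omega_{A,\tau}-\adeg\omega_{A,\bar\tau}\bigr|\ll_\epsilon\Delta^\epsilon+\log d(s).
\end{equation}

On the other hand, $\omega_{A,\tau}\subset\omega_{\sigma,s}$ and $\omega_{A,\bar\tau}\subset\omega_{\bar\sigma,s}$ are the images of $e_\tau$ and $e_{\bar\tau}$. By \eqref{eqn:projector}, both projectors have $h^+\ll\log\Delta$. Let $\eta$ be the least value of $|\sum_I\mu_i-\sum_J\nu_j|$ with $0<|I|+|J|<n$. It is positive because $C$ is asymmetric. Applying Lemma \ref{lem:summand} twice, with $\eta/4$ in place of $\epsilon$, we obtain sets $I$ and $J$ with $|I|+|J|=a$, and hence
\[ \bigl|\adeg\omega_{A,\tau}-\adeg\omega_{A,\bar\tau}\bigr|\geq\tfrac12\eta\,h(s)-O(\log\Delta). \]
Comparing this with \eqref{eqn:upper} proves the theorem. \qed

\section{Proving Theorems \ref{teo:main}, \ref{teo:general} and \ref{teo:pencil}}\label{sec:finite}

\subsection{Large Galois orbits}

\begin{theorem}\label{teo:galois}
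Let $C\to S$ be an asymmetric curve. There are constants $c$ and $\kappa'$ such that every exceptional point $s\in C(\Qbar)$ satisfies
\[ \max\{\Delta(s),h(s)\}\leq c\,d(s)^{\kappa'}. \]
\end{theorem}

\begin{proof}
Every non-zero endomorphism satisfies $\tr(ff^\dagger)\gg1$. By (A3), Lemma \ref{lem:compare} and Minkowski's second theorem, $\End(\cA_s)\otimes\bQ$ is therefore spanned by endomorphisms with $\tr(ff^\dagger)\ll(d(s)h(s))^\kappa$.

Let $(\alpha_i)$ be a basis of $\cO_E$, with trace-dual basis $(\alpha_i^*)$. The map $f\mapsto D_E\sum\alpha_if\alpha_i^*$ preserves $\End(\cA_s)$ and has bounded norm. Over $\bQ$, its image is the centraliser of $E$. It must send one of our spanning elements outside $E$, so
\[ \Delta(s)\ll(d(s)h(s))^\kappa. \]
Now apply Theorem \ref{teo:ht} with $\epsilon=1/(2\kappa)$.
\end{proof}

\subsection{Counting}

The next statement does not require coprimality.

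\begin{proposition}\label{prop:finite}
Suppose that $p,q\geq2$, and let $C\to S$ be an asymmetric curve with Hodge generic image. Then $C(\Qbar)$ contains only finitely many exceptional points.
\end{proposition}

\begin{proof}
Suppose that there are infinitely many. By Theorem \ref{teo:galois} and Northcott's theorem, their degrees $d=d(s)$ are unbounded.

Cover $C(\bC)$ by finitely many sets $U$, each a relatively compact coordinate disc or a small sector at a point of $\ov C\setminus C$. On each $U$, trivialise the local system $H^1(\cA_s,\bZ)$, with fibre $W$. The subspaces $\omega_{\sigma,s}\subset W_\sigma\subset W\otimes\bC$ define a period map
\[ \Pi\colon U\to\Gr(p,W_\sigma). \]
It is definable in $\bR_{\mathrm{an,exp}}$, because on a sector it is the product of $\exp(N\log z)$, with $N$ nilpotent, and a map holomorphic at $z=0$ \cite{Schmid}. Hence the set
\[ Y_U:=\left\{(f,s)\in\End_{\cO_E}(W)_\bR\times U:\ \begin{array}{l}f_\sigma\text{ is diagonalisable and not scalar,}\\ f_\sigma\Pi(s)\subset\Pi(s)\end{array}\right\} \]
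is definable, where $f_\sigma$ denotes the restriction of $f$ to $W_\sigma$.

Let $s$ be exceptional. Its conjugates $s'$ over $K_0$ are exceptional with the same value of $\Delta$, and some $U$ contains $\gg d$ of them. For each such $s'$, an endomorphism $f$ as in \eqref{eqn:f} gives a point $(f,s')\in Y_U$ with $f$ integral. On a disc, the Hodge norm on $W$ is comparable to a fixed norm. On a sector, the two differ by at most a power of $\log(1/|z|)$ \cite{Schmid}, and $\log(1/|z(s')|)\ll d\,h(s)$ by Liouville's inequality. By Theorem \ref{teo:galois}, the entries of $f$ are therefore $\ll d^{O(1)}$.

For large $d$, the counting theorem of Pila and Wilkie, in the form given by Habegger and Pila \cite[Cor.~7.2]{HP16}, now yields a continuous definable path
\[ t\mapsto(f(t),s(t))\in Y_U \]
with $f(t)$ semialgebraic and $s(t)$ non-constant. The maps $f(t)_\sigma$ lie in a complex constructible set $T$ of dimension at most $1$ that consists of diagonalisable non-scalar maps.

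Consider an element of $T$. Each component of the locus of its invariant subspaces in $\Gr(p,W_\sigma)$ is a product of Grassmannians $\Gr(p_i,p_i+q_i)$, one for each eigenspace. Here $\sum p_i=p$, $\sum q_i=q$ and $0<p_1+q_1<n$. The codimension of this component is
\[ \sum_{i\neq j}p_iq_j\ \geq\ p_1(q-q_1)+q_1(p-p_1)\ \geq\ \min\{p,q\}\ \geq\ 2. \]
The union of these loci over $T$ is thus not Zariski dense. By analytic continuation from the path $s(t)$, the image of the universal cover of $C(\bC)$ in $\Gr(p,W_\sigma)$ is not Zariski dense either. Its Zariski closure is stable under monodromy.

Since $C$ is Hodge generic and $C\to S$ is not constant, the connected algebraic monodromy group is a non-trivial normal $\bQ$-subgroup of $\gG^\der$ \cite[Thm.~1]{Andre}. As $\gG^\der$ is almost $\bQ$-simple, the two groups are equal. But $\gG^\der(\bC)$ acts transitively on $\Gr(p,W_\sigma)$, which is a contradiction.
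\end{proof}

\subsection{Special subvarieties}

We use the following theorem of Serre \cite[Prop.~5]{Serre}. Suppose that a connected reductive subgroup of $\GL_n(\bC)$ acts irreducibly and contains a cocharacter whose only weights are $0$ and $1$, with positive coprime multiplicities. Then the subgroup is $\GL_n(\bC)$.

\begin{lemma}\label{lem:generic}
Suppose that $S$ has coprime signature. Let $s\in S(\bC)$, and suppose that $E$ is its own centraliser in $\End(\cA_s)\otimes\bQ$. Then $s$ is Hodge generic and $\End(\cA_s)=\cO_E$.
\end{lemma}

\begin{proof}
Let $\gM\subset\gG$ be the Mumford--Tate group of $W:=H^1(\cA_s,\bQ)$, and put $\mathfrak m:=\Lie\gM^\der_\bC$. The hypothesis says that every eigenspace $W_\tau$ is an irreducible representation of $\gM_\bC$. Serre's theorem, applied to the Hodge cocharacter, shows that $\mathfrak m\to\mathfrak{sl}(W_\sigma)$ is surjective. Since $\gM$ is defined over $\bQ$, the map $\mathfrak m\to\mathfrak{sl}(W_\tau)$ is surjective for every $\tau$. Its kernel $\mathfrak k_\tau$ is a maximal ideal.

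Suppose that $\mathfrak k_\tau=\mathfrak k_\rho$ with $\rho\neq\tau,\bar\tau$. After conjugating by an automorphism of $\bC$, we may assume that $\tau=\sigma$. Then $W_\rho$ is isomorphic, as an $\mathfrak m$-module, to $W_\sigma$ or to its dual. On each eigenspace, the derivative of the Hodge cocharacter differs from its component in $\mathfrak m$ by a scalar. Comparing multiplicities gives $\{p_\rho,p_{\bar\rho}\}=\{p,q\}$, which the definition of coprime signature excludes.

Distinct pairs $\{\tau,\bar\tau\}$ therefore give distinct maximal ideals, and $\mathfrak m$ surjects onto the product of the corresponding algebras $\mathfrak{sl}(W_\tau)$. Thus $\gM^\der=\gG^\der$, and $s$ is Hodge generic. Since $n\geq3$, the $W_\tau$ are pairwise non-isomorphic as $\mathfrak m$-modules. Hence $\End(\cA_s)\otimes\bQ=E$.
\end{proof}

\subsection{Proof of Theorem \ref{teo:main}}

Suppose that a point of $C(\bC)\setminus C(\Qbar)$ is exceptional. Then the geometric generic fibre has an $E$-linear endomorphism outside $E$. This endomorphism extends over a finite cover of $C$. So every point of $C(\Qbar)$ is exceptional, and $\Delta$ is bounded. By Theorem \ref{teo:ht}, points of bounded degree on $C$ then have bounded height, which is false.

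All exceptional points are therefore algebraic, and Lemma \ref{lem:generic} shows that $C$ has Hodge generic image. By Proposition \ref{prop:finite}, there are only finitely many exceptional points. Lemma \ref{lem:generic} applies to all the others. \qed

\subsection{Proof of Theorems \ref{teo:general} and \ref{teo:pencil}}

Suppose that $\gcd(p,q)=1$, and that $\omega_\sigma$ and $\omega_{\bar\sigma}$ are semistable on $\ov C$ of the same degree $\delta>0$. Then
\[ \sum_{i\in I}\mu_i-\sum_{j\in J}\nu_j=\delta\Bigl(\frac{|I|}p-\frac{|J|}q\Bigr), \]
which vanishes only when $(|I|,|J|)$ is $(0,0)$ or $(p,q)$. So $C$ is asymmetric. Theorem \ref{teo:general} now follows from Theorem \ref{teo:main} and Proposition \ref{prop:ci}. Theorem \ref{teo:pencil} follows from Theorem \ref{teo:main} and Proposition \ref{prop:pencil}. \qed

\appendix
\section{Semistability of Hodge bundles}

We begin with complete intersections.

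\begin{proposition}\label{prop:ci}
Suppose that $p,q\geq2$ and that $m$ is sufficiently large. Then a general complete intersection of $\dim S-1$ members of $|\cO(m)|$ is a smooth irreducible curve in $S$, on which $\omega_\sigma$ and $\omega_{\bar\sigma}$ are semistable of the same positive degree.
\end{proposition}

\begin{proof}
The variety $S^*$ is normal, and its boundary is empty or has codimension at least $2$. Slopes with respect to $\cO(1)$ are therefore defined for torsion-free sheaves on $S$. We claim that $\omega_\sigma$ is semistable. We may check this over $\bC$. Let $\cF$ be its maximal destabilising subsheaf.

Let $\gamma\in\gG^\der(\bQ)$ and put $S':=(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash X^+$. The maps $x\mapsto x$ and $x\mapsto\gamma x$ induce finite morphisms $\pi_1,\pi_2\colon S'^*\to S^*$. On $S'$, the element $\gamma$ identifies $\pi_1^*\omega_\tau$ with $\pi_2^*\omega_\tau$ for every $\tau$, and so identifies the two pullbacks of $\cO(1)$. In characteristic zero, semistability is preserved by finite pullback \cite[Lemma~3.2.2]{HL}. Hence $\pi_1^*\cF$ and $\pi_2^*\cF$ are both the maximal destabilising subsheaf on $S'$, and they correspond under $\gamma$.

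The pullback of $\cF$ to $X^+$ is thus invariant under $\gG^\der(\bQ)$. This group is dense in $\gG^\der(\bR)$, which is transitive on $X^+$. The locus where the pullback fails to be a subbundle is closed, proper and invariant, so it is empty. By continuity, the subbundle is invariant under $\gG^\der(\bR)$. The stabiliser of a point acts irreducibly on the fibre of $\omega_\sigma$, through the full unitary group. So $\cF=\omega_\sigma$, as claimed. The same argument applies to $\omega_{\bar\sigma}$.

By Flenner's theorem \cite[Thm.~7.1.1]{HL}, applied to the reflexive extensions to $S^*$, both bundles remain semistable on a general complete intersection curve $C$ of large degree. By Bertini's theorem, $C$ is smooth and irreducible and avoids the boundary. On $C$ we have the exact sequence
\[ 0\to\omega_\sigma\to H^1_{DR}(\cA/C)_\sigma\to\omega_{\bar\sigma}^\vee\to0. \]
The middle term carries a connection, so it has degree zero. Hence $\deg\omega_\sigma=\deg\omega_{\bar\sigma}$.

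Finally, the curvature of $\det\omega_\sigma$ is the pullback of an invariant K\"ahler form on the factor of $X^+$ attached to $\sigma$. A general $C$ is not everywhere tangent to the fibres of the projection to this factor, so the degree is positive.
\end{proof}

Now let $\ell$, $k$ and $P$ be as in Theorem \ref{teo:pencil}, and put $r:=\ell k-1$. For $P(t)\neq0$, the regular differentials on the smooth projective model of $y^\ell=P(x)(x-t)$ are spanned by the forms
\[ g(x)\,dx/y^j,\qquad 1\leq j\leq\ell-1,\quad\deg g\leq jk-2. \]
Those with a given $j$ form an eigenbundle $\omega_j$, of rank $jk-1$, for $E=\bQ(\zeta_\ell)$. Put $j_\pm:=(\ell\pm1)/2$, and choose $\sigma$ so that $\omega_\sigma=\omega_{j_-}$ and $\omega_{\bar\sigma}=\omega_{j_+}$.

Adding level structure, we obtain a Galois cover $\pi\colon\ov C\to\bP^1$ and a morphism $C\to S$, where $C$ is the preimage of $\{t\in\mathbb A^1:P(t)\neq0\}$. We have $p=j_-k-1\geq2$ and $q=p+k$, so $\gcd(p,q)=\gcd(p,k)=1$. The ranks $jk-1$ are distinct. Thus $S$ has coprime signature.

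\begin{proposition}\label{prop:pencil}
The bundles $\omega_{j_-}$ and $\omega_{j_+}$ on $\ov C$ are semistable of the same positive degree. In particular, $C\to S$ is not constant.
\end{proposition}

\begin{proof}
Let $j\in\{j_-,j_+\}$, and fix a norm $|\cdot|$ on the polynomials $g$. Up to a constant, the Hodge norm is given by
\[ \|g\|_t^2=\int_{\bC}|g(x)|^2\,|P(x)(x-t)|^{-2j/\ell}\,|dx\wedge d\bar x|. \]
As $t\to\infty$, we have $\|g\|_t\asymp|t|^{-j/\ell}|g|$. Indeed, the integral without the factor $x-t$ converges, and the disc $|x-t|\leq|t|/2$ contributes only $O(|t|^{-2}|g|^2)$.

As $t$ tends to a root $\alpha$ of $P$, we have
\[ \|g\|_t^2\asymp\begin{cases}|g|^2&\text{if }j=j_-,\\ |g|^2+|g(\alpha)|^2\,|t-\alpha|^{-2/\ell}&\text{if }j=j_+.\end{cases} \]
To see this, note that the integral of $|(x-\alpha)(x-t)|^{-2j/\ell}$ near $\alpha$ is bounded for $j=j_-$. By rescaling, it has order $|t-\alpha|^{2-4j/\ell}=|t-\alpha|^{-2/\ell}$ for $j=j_+$. In both cases it is bounded once a factor $|x-\alpha|^2$ is inserted.

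The maximal destabilising subbundle of $\omega_j$ is invariant under the Galois group of $\pi$. It therefore suffices to test subbundles $\cF$ that come generically from a subbundle $\cF_0$ of the trivial bundle of polynomials on $\bP^1$. Let $\cF_0$ have rank $b$ and degree $-e\leq0$. Let $w$ be the number of roots $\alpha$ of $P$ such that $g\mapsto g(\alpha)$ is non-zero on the fibre of $\cF_0$ at $\alpha$.

The Hodge metric has only logarithmic singularities on $\ov C$. So the order of a rational section of $\det\cF$ at any point is the exponent in the growth of its Hodge norm. The estimates above give
\[ \frac{\deg\cF}{\deg\pi}=\begin{cases}bj_-/\ell-e&\text{if }j=j_-,\\ bj_+/\ell-e-w/\ell&\text{if }j=j_+.\end{cases} \]
For the whole bundle, $e=0$ and $w=r$. The resulting numbers $pj_-/\ell$ and $(qj_+-r)/\ell$ are equal and positive. The formula also shows that $\omega_{j_-}$ is semistable.

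For $\omega_{j_+}$, we must prove that $\ell e+w\geq br/q$. Write $\cF_0$ as a sum of line bundles of degree at most $0$, and let $b_0$ of them be trivial. Then $e\geq b-b_0$. If $b_0=0$, we have $\ell e\geq\ell b\geq br/q$, because $q\geq k$.

If $b_0\geq1$, then $\cF_0$ contains a constant $b_0$-dimensional space of polynomials of degree less than $q$. Such a space has at most $q-b_0$ common zeros, so $w\geq r-q+b_0$. Therefore
\[ \ell e+w\geq r-q+b\geq br/q, \]
where the last inequality is $(r-q)(q-b)\geq0$.
\end{proof}

\end{document}
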